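\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\def\rr{{\mathbb R}}
\def\dd{{\mathbb D}}
\def\fn{{\mathfrak n}}
\def\fs{{\mathfrak s}}
\def\fg{{\mathfrak g}}
\def\cu{{\mathcal U}}
\def\cd{{\mathcal D}}
\def\cf{{\mathcal F}}
\def\ck{{\mathcal K}}
\def\cm{{\mathcal M}}
\def\Ad{\operatorname{Ad}}
\def\ls{\lesssim}
\def\ez{\varepsilon}
\def\lz{\lambda}
\def\dz{\delta}
\def\sz{\sigma}

\begin{document}

\title{\Large\bf Area integrals and admissible convergence on symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}\quad
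Let $X$ be a Riemannian symmetric space of noncompact type and of rank $d$, and let $u$ be a strongly harmonic function on $X$, of arbitrary growth. We prove that $u$ has an admissible limit at almost every point of the Furstenberg boundary at which its $d$-parameter area integral is finite. We also show that the converse holds precisely when $X$ is a product of spaces of rank one. On any other $X$, no area integral formed from finitely many left-invariant differential operators of the Iwasawa group $NA$ characterizes admissible convergence. This determines how far the area theorem of Calder\'on and Stein extends to symmetric spaces. It goes beyond the theorems of Kor\'anyi and Putz for rank one spaces and their products, and those of Malliavin--Malliavin and Brossard for the bidisc. As examples, we treat positive definite matrices, bounded symmetric domains and polydiscs.

\section{Introduction}

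A classical theme of harmonic analysis is to read off the boundary behaviour of a harmonic function from its gradient. The model is the area theorem: up to a null set, a harmonic function on a half-space has nontangential limits exactly where its Lusin area integral is finite. This is due to Marcinkiewicz--Zygmund and Spencer in the plane, and to Calder\'on \cite{Ca} and Stein \cite{S61} in higher dimensions. The theorem is local, and requires neither a growth condition nor a boundary distribution. The disc and the polydisc are the simplest symmetric spaces of noncompact type, and the following functions generalize their harmonic and multiharmonic functions.

\begin{defn}
Let $X=G/K$ be a Riemannian symmetric space of noncompact type, and let $\dd(X)$ be the algebra of $G$-invariant differential operators on $X$. A smooth function $u$ on $X$ is \emph{strongly harmonic} if $Du=0$ for every $D\in\dd(X)$ with $D1=0$.
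\end{defn}

Poisson integrals belong to this class. Their admissible convergence is understood in every rank; see Helgason--Kor\'anyi \cite{HK}, Stein \cite{S83} and Sj\"ogren \cite{Sj}. Much less is known about the area theorem. Putz \cite{Pu} proved it for complex hyperbolic spaces, and Kor\'anyi and Putz \cite{KP1} for all spaces of rank one. On the bidisc, M.-P. and P. Malliavin \cite{MM} showed that nontangential boundedness implies the finiteness of a two-parameter area integral, and Brossard \cite{Br} proved the converse. An area theorem for products of rank one spaces is in \cite{KP2}. In these results the boundary can be approached one variable at a time, and the function satisfies a second order equation in each variable. An irreducible space of higher rank has no such structure, and to our knowledge the following question has remained open there.

{\it Question 1: On an arbitrary symmetric space of noncompact type, does the finiteness of an area integral imply admissible convergence almost everywhere?}

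There is also a large literature on global inequalities between multi-parameter maximal functions and area integrals, which begins with Gundy and Stein \cite{GS}. Recent contributions concern products of stratified groups \cite{CFLY}, tube domains over polyhedral cones \cite{FGWW}, and distribution inequalities on $\rr^n\times\rr^m$ \cite{Ch}. For the noncommuting filtrations of a triangle building, Steger and Trojan \cite{ST} obtained $L^p$ estimates with $p>1$. None of these papers treats the local problem on an irreducible symmetric space. Since there is some freedom in defining an area integral on such a space, we state the full problem as follows.

{\it Question 2: For which symmetric spaces is there an area integral whose finiteness is equivalent, almost everywhere, to admissible convergence?}

We answer both questions. First, Theorem \ref{t1} gives a positive answer to Question 1 in every rank. Its proof has features in common with the radial maximal characterization of Hardy spaces by Yang and Zhou \cite{YZ}. They split a test function into a multiple of a fixed approximation of the identity and a cancellative remainder. They then expand the remainder by a homogeneous reproducing formula, whose sample points may be chosen where the data are small. This leads to a pointwise bound by the Hardy--Littlewood maximal function of a radial maximal function.

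Here there is no boundary distribution to test, and we split the operation of evaluating $u$. In each of the $d$ directions we write $1=\pi_i+(1-\pi_i)$, with $\pi_i$ a polynomial in the $i$-th vertical derivative. The part $\pi_iu$ acts as the approximation of the identity, and $(1-\pi_i)u$ is the cancellative remainder. This gives an exact and \emph{local} reproducing formula. We estimate its coefficients from those boundary points at which the area integral is small, and then, following \cite{YZ}, control $u$ in admissible domains by the strong maximal function of a radial maximal function.

Secondly, we answer Question 2: such an area integral exists if and only if $X$ is a product of spaces of rank one; see Theorems \ref{t2} and \ref{t3} and Corollary \ref{c1}. The obstruction is explicit. Whenever two simple roots are not orthogonal, there are strongly harmonic functions that concentrate at a single scale in one direction and decay in all the others. Lacunary sums of them defeat every candidate.

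Finally, we specialize these results to $\mathrm{SL}(3,\rr)/\mathrm{SO}(3)$, to holomorphic functions on bounded symmetric domains, and to polydiscs.

Section 2 contains the definitions and the known facts that we use. The main results are stated in Section 3, applied in Section 4 and proved in Section 5.

We write $[d]=\{1,\dots,d\}$, $\rr_+=(0,\infty)$ and $dt/t=\prod_idt_i/t_i$. Products, quotients and inequalities of vectors are taken coordinatewise. The notation $a\ls b$ means $a\le Cb$ with an inessential constant $C$. The exponents $C$ and $\ez>0$ may change between occurrences.

\section{Preliminaries}

Let $G$ be connected and semisimple, with finite center and no compact factors. Let $G=NAK$ be an Iwasawa decomposition and $o=eK$. Denote by $\alpha_1,\dots,\alpha_d$ the simple restricted roots, by $W$ the Weyl group, and by $\rho$ half the sum of the positive roots counted with multiplicity. The Lie algebra $\fn$ of $N$ is the sum of the positive root spaces $\fg_\beta$, and is generated by the $\fg_{\alpha_i}$. We identify $\mu=\sum_i\mu_i\alpha_i$ with $(\mu_1,\dots,\mu_d)$ and put $t^\mu=\prod_it_i^{\mu_i}$.

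Let $H_1,\dots,H_d$ be the basis dual to the simple roots. For $t\in\rr_+^d$ set $a_t=\exp\sum_i(\log t_i)H_i$ and $\dz_tx=a_txa_t^{-1}$, $x\in N$. We identify $X$ with the group $S=NA$ and write $(x,t)$ for $xa_to$. Then
$$(x,t)(y,\sz)=(x\,\dz_ty,\ t\sz),$$
and the Riemannian measure is a multiple of $t^{-2\rho}\,dx\,dt/t$. The group $N$ is an open subset of full measure in the Furstenberg boundary.

Fix a basis of the Lie algebra $\fs$ of $S$ consisting of $H_1,\dots,H_d$ and of root vectors. Give $\fn$ the norm for which these root vectors are orthonormal, and put $B_r=\exp\{Y\in\fn:\|Y\|<r\}$. Note that $\dz_tB_r\subset\dz_sB_r$ when $t\le s$.

\begin{defn}
For $x\in N$, $r,\tau>0$ and $I\subset[d]$, let
$$\Gamma_I(x;r,\tau)=\{(y,t):\ y\in x\,\dz_tB_r,\ \ t_i<\tau e^r\ \text{for all }i,\ \ t_j>\tau e^{-r}\ \text{for }j\notin I\}.$$
The set $\Gamma(x;r,\tau)=\Gamma_{[d]}(x;r,\tau)$ is a truncated admissible domain, and the other $\Gamma_I$ are neighbourhoods of its faces. We omit $\tau$ when $\tau=1$.

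A function $u$ is \emph{admissibly bounded} at $x$ if it is bounded on some $\Gamma(x;r,\tau)$. It has the \emph{admissible limit} $\ell$ at $x$ if, for every $r$, $u(y,t)\to\ell$ as $\max_it_i\to0$ with $(y,t)\in\Gamma(x;r)$.
\end{defn}

The enveloping algebra $\cu$ of $\fs$ acts on $X=S$ by left-invariant operators. Thus $H_i$ acts as $t_i\partial_{t_i}$, and $Y\in\fg_\beta$ acts as $t^\beta$ times the left-invariant field $Y$ on $N$. Put
$$\fn^i=\bigoplus_{\beta_i>0}\fg_\beta,\qquad \fs^i=\fn^i\oplus\rr H_i .$$
These are ideals of $\fs$. The ideal $\fs^i$ is tangent to the fibres of the projection of $X$ onto the boundary component reached as $t_i\to0$.

\begin{defn}
A \emph{monomial} is a product of basis vectors of $\fs$. Its \emph{degree} is the sum of the roots of those factors that are root vectors. It \emph{covers} $I\subset[d]$ if, for each $i\in I$, one of its factors lies in $\fs^i$. We set
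$$|\nabla_Iu|^2=\sum_D|Du|^2,$$
where $D$ runs over the monomials that cover $I$ and have at most $|I|$ factors. In particular, $|\nabla_\emptyset u|=|u|$. The span of these monomials is denoted by $\cd_I$, and the span of those made of root vectors only by $\cd_I^0$.
\end{defn}

\begin{defn}\label{darea}
The \emph{area integral} of $u$ is given by
$$A(u)(x;r,\tau)^2=\sum_{\emptyset\ne I\subset[d]}\ \iint_{\Gamma_I(x;r,\tau)}|\nabla_Iu(y,t)|^2\,t^{-2\rho}\,dy\,\frac{dt}t .$$
More generally, for a finite family $\cf$ of pairs $(I,D)$ with $\emptyset\neq I\subset[d]$ and $D\in\cu$, put
$$A_\cf(u)(x;r,\tau)^2=\sum_{(I,D)\in\cf}\ \iint_{\Gamma_I(x;r,\tau)}|Du(y,t)|^2\,t^{-2\rho}\,dy\,\frac{dt}t .$$
An area integral is \emph{finite at $x$} if it is finite for some $r$ and $\tau$.
\end{defn}

\begin{rem}\label{rmon}
(i) In rank one, $A(u)^2$ is comparable to the integral of the squared Riemannian gradient over an admissible domain. For a product of rank one spaces, $\nabla_I$ is the product of the gradients in the factors indexed by $I$. The terms with $I\ne[d]$ are needed already on the bidisc, because $u$ may depend on one variable only.

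(ii) Replacing two adjacent factors of a monomial by their commutator gives a combination of shorter monomials. These have the same degree and cover at least the same sets, since the $\fs^i$ are ideals. For the same reason, $\cd_I$ is $\Ad(S)$-invariant and $\cd_I^0$ is $\Ad(N)$-invariant. Moreover, every monomial that covers $I$ lies in $\cu\cd_I$. To see this, select at most $|I|$ factors that cover $I$, move the other factors to the left, and use induction on the length.
\end{rem}

We use the following standard facts. For (P1) and (P2) see \cite[Chapter II, \S5 and Chapter IV, \S2]{He}.

{\bf (P1)} (Harish-Chandra.) Each function $t^\mu$ is a joint eigenfunction of $\dd(X)\subset\cu$. The map that sends $D$ to its eigenvalue on $t^{\rho-\lz}$, regarded as a function of $\lz$, is an isomorphism onto the $W$-invariant polynomials.

Let $\Theta$ be a set of simple roots, and let $N^\Theta$ be the subgroup corresponding to the positive roots outside the span of $\Theta$. Then $N^\Theta\backslash X=X_\Theta\times A_\Theta$, where $X_\Theta$ is a symmetric space of rank $|\Theta|$ and $A_\Theta\subset A$ is the common kernel of the roots in $\Theta$. The Levi subgroup normalizes $N^\Theta$. Hence $\dd(X)$ acts on left $N^\Theta$-invariant functions through invariant operators on $X_\Theta\times A_\Theta$. Such an operator is again determined by its eigenvalues on the functions $t^\mu$. In rank one, the invariant operators are the polynomials in the Laplacian.

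{\bf (P2)} A strongly harmonic $u$ satisfies $u(go)=\int_Ku(gkg'o)\,dk$ for $g,g'\in G$. Consequently there are probability densities $m\in C_c^\infty(S)$, supported as near to the identity as we wish, such that
$$u(z)=\int_Su(zg)\,m(g)\,dg\qquad(z\in S).$$

{\bf (P3)} Order the root vectors $Y_1,\dots,Y_n$ of our basis by height. In the coordinates $\exp(s_1Y_1)\cdots\exp(s_nY_n)$, Haar measure is Lebesgue measure and $\dz_t$ acts diagonally. So averages over the sets $x\dz_tB_r$ are bounded above and below by iterated averages along one-parameter subgroups. This has three consequences.
\begin{enumerate}
\item[(a)] The average of $|f|$ over $x\dz_tB_r$ is at most $C_r\cm f(x)$. Here $\cm$ is the composition of the one-dimensional maximal operators along the $Y_k$, which is bounded on $L^2(N)$.
\item[(b)] Almost every point $x$ of a measurable set $E$ is a \emph{density point}: for every $r$, $|x\dz_tB_r\setminus E|/|\dz_tB_r|\to0$ as $\max_it_i\to0$.
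\item[(c)] For $r,c>0$ and almost every $x\in E$, the infimum of $|E\cap x\dz_tB_r|/|\dz_tB_r|$ over $\max_it_i\le c$ is positive.
\end{enumerate}
Statement (b) follows from (a) in the usual way. For (c), let $f\ge0$ be bounded. By Lebesgue's theorem, $\inf_{0<h\le C}\frac1{2h}\int_{-h}^hf(x\exp sY_k)\,ds$ is positive at almost every $x$ with $f(x)>0$. Apply this $n$ times, starting from $f=\mathbf 1_E$.

\section{Main results}

We begin with the answer to Question 1.

\begin{thm}\label{t1}
Let $X$ be a symmetric space of noncompact type and let $u$ be strongly harmonic on $X$. Then $u$ has a finite admissible limit at almost every $x\in N$ at which $A(u)$ is finite.
\end{thm}

\begin{rem}
No growth of $u$ is assumed. The aperture $r$ in the hypothesis may be arbitrarily small and may depend on $x$, while the conclusion holds for all apertures. The parameters $t_1,\dots,t_d$ tend to $0$ independently of each other.
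\end{rem}

The next theorem shows that the converse fails as soon as $X$ has an irreducible factor of higher rank, and that changing the area integral does not help.

\begin{thm}\label{t2}
Suppose that $X$ is not a product of spaces of rank one.

(i) There is a strongly harmonic $u$ with admissible limit $0$ at every $x\in N$ such that $A(u)(x;r,\tau)=\infty$ for all $x$, $r$ and $\tau$. Even the term with $I=[d]$ is infinite.

(ii) For every family $\cf$ as in Definition \ref{darea}, there is a strongly harmonic $u$ with one of the following two properties.
\begin{enumerate}
\item[(a)] The function $u$ has admissible limit $0$ everywhere on $N$, and $A_\cf(u)(x;r,\tau)=\infty$ for all $x$, $r$ and $\tau$.
\item[(b)] The function $u$ is admissibly bounded at no point of $N$, and $A_\cf(u)(x;r,\tau)<\infty$ for all $x$, $r$ and $\tau$.
\end{enumerate}
\end{thm}

On the remaining spaces the area theorem holds in full.

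\begin{thm}\label{t3}
Let $X$ be a product of spaces of rank one and let $u$ be strongly harmonic on $X$. For almost every $x\in N$, the following are equivalent:
\begin{enumerate}
\item[(i)] $u$ has a finite admissible limit at $x$;
\item[(ii)] $u$ is admissibly bounded at $x$;
\item[(iii)] $A(u)$ is finite at $x$.
\end{enumerate}
\end{thm}

Theorems \ref{t2} and \ref{t3} together answer Question 2.

\begin{cor}\label{c1}
The following are equivalent:
\begin{enumerate}
\item[(i)] there is a family $\cf$ such that, for every strongly harmonic $u$, the set where $A_\cf(u)$ is finite and the set where $u$ has a finite admissible limit differ by a null set;
\item[(ii)] $X$ is a product of spaces of rank one.
\end{enumerate}
\end{cor}

\begin{rem}
(i) We make no claim of novelty for the implication from (ii) to (iii) in Theorem \ref{t3}, which belongs to \cite{MM,KP2}. We include its proof, by the cut-off method of \cite{MM}, so that Corollary \ref{c1} is proved for the definitions used here.

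(ii) Theorem \ref{t2} concerns the class of all strongly harmonic functions. We do not decide whether the converse of Theorem \ref{t1} holds in smaller classes, such as holomorphic functions or Poisson integrals of measures.
\end{rem}

\section{Applications to some classical domains}

{\bf (I) Positive definite matrices}

Let $X=\mathrm{SL}(3,\rr)/\mathrm{SO}(3)$. Then $N$ is the Heisenberg group of upper unipotent matrices, with entries $x=n_{12}$, $y=n_{23}$ and $z=n_{13}$, and $\dz_t(x,y,z)=(t_1x,t_2y,t_1t_2z)$. The root vectors act as
$$Y_1=t_1\partial_x,\qquad Y_2=t_2(\partial_y+x\partial_z),\qquad Z=t_1t_2\partial_z .$$
The ideal $\fs^i$ is spanned by $Y_i$, $Z$ and $t_i\partial_{t_i}$. Theorem \ref{t1} and the proof of Theorem \ref{t2} give the following.

\begin{prop}
On $\mathrm{SL}(3,\rr)/\mathrm{SO}(3)$, the finiteness of $A(u)$ implies admissible convergence almost everywhere. With $\lz_k=2^{k^2}$, the function
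$$u=t_2^2\sum_{k\ge1}k^{-1/2}\,\lz_kt_1\,e^{\lz_k(\mathrm ix-t_1)}$$
is strongly harmonic and satisfies $|u|\ls t_2^2$, but $A(u)$ is infinite everywhere.
\end{prop}

{\bf (II) Holomorphic functions on bounded symmetric domains}

Let $X$ be a bounded symmetric domain in its circled realization. The group $K$ acts linearly and contains the rotations $\zeta\mapsto e^{\mathrm i\theta}\zeta$. So if $u$ is pluriharmonic and $g\in G$, the $K$-average of $u\circ g$ is constant. It follows that $u$ is strongly harmonic, and Theorem \ref{t1} applies.

\begin{prop}
A holomorphic or pluriharmonic function on a bounded symmetric domain has a finite admissible limit at almost every point of $N$ at which its area integral is finite.
\end{prop}

{\bf (III) Multiharmonic functions}

Let $X$ be the product of $d$ upper half-planes. Then the strongly harmonic functions are those that are harmonic in each variable. Up to constants depending on $r$ and $\tau$, the $I$-th term of $A(u)^2$ equals $\iint_{\Gamma_I}|(\prod_{i\in I}\nabla_{y_i,t_i})u|^2\,dy\,dt$, with Euclidean gradients. Theorem \ref{t3} takes the following form; for $d=2$ compare \cite{MM,Br}.

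\begin{prop}
For every $d$, a function harmonic in each of $d$ half-plane variables has nontangential limits at almost the same points of $\rr^d$ as those at which its area integral is finite.
\end{prop}

\section{Proofs of the main theorems}

We first derive the splitting of $u$. For $\beta\in\{0,1,2,\dots\}^d$, let $\cu_\beta$ be the span of the monomials of degree $\beta$, and put $\cu_{\ge\beta}=\sum_{\beta'\ge\beta}\cu_{\beta'}$. Then $H_iQ=Q(H_i+\beta_i)$ for $Q\in\cu_\beta$, and $\fn^i\cu=\cu_{\ge\alpha_i}$. The next lemma is a form of the relations of Harish-Chandra that underlie the asymptotic expansions of eigenfunctions.

\begin{lem}\label{l1}
For each $i$ there is a polynomial $p_i$ such that $p_i(H_i)u\in\cu_{\ge\alpha_i}u$ for every strongly harmonic $u$. It has a simple root at $0$, and all its other roots are positive.
\end{lem}

\begin{proof}
Write
$$\prod_{H\in W\cdot H_i}\bigl(T-\rho(H_i)+\lz(H)\bigr)=\sum_kc_k(\lz)T^k .$$
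The $c_k$ are $W$-invariant, so by (P1) they correspond to operators $D_k\in\dd(X)$. The product vanishes at $T=(\rho-\lz)(H_i)$. Hence $Q=\sum_kH_i^kD_k$ annihilates every $t^{\rho-\lz}$.

Let $\Theta$ consist of the simple roots other than $\alpha_i$, so that $N^\Theta=\exp\fn^i$ and $H_i$ generates $A_\Theta$. Then $Q$ induces an invariant operator on $X_\Theta\times A_\Theta$, and this operator is zero by (P1). This means that $Q\in\fn^i\cu$.

Constants correspond to $\lz=\rho$, so $D_ku=c_k(\rho)u$. Therefore $Qu=p_i(H_i)u$, where
$$p_i(T)=\prod_{H\in W\cdot H_i}\bigl(T-\rho(H_i-H)\bigr).$$
Since $H_i$ is dominant and $\rho$ is strictly dominant, $\rho(H_i-H)>0$ whenever $H\ne H_i$.
\end{proof}

Let $h$ be the largest height of a root and $M=2hd$. By Lemma \ref{l1}, the polynomial $\prod_{k=0}^{M-1}p_i(T-k)$ equals $Tq_i(T)$ with $q_i(0)\ne0$. Define
$$\pi_i=q_i(H_i)/q_i(0).$$
Then $1-\pi_i$ is divisible by $H_i$. For a partition $[d]=I\sqcup J\sqcup L$, put
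$$\Lambda_{I,J,L}=\prod_{i\in I}H_i\pi_i\ \prod_{j\in J}(1-\pi_j)\ \prod_{l\in L}\pi_l .$$

\begin{lem}\label{l2}
If $u$ is strongly harmonic, then $\Lambda_{I,J,L}u$ is a finite sum of terms $DQu$ with $D\in\cd_I^0$ and $Q\in\cu\cd_{I\cup J}$.
\end{lem}

\begin{proof}
Let $Q\in\cu_\beta$ and $\beta_i=k$. Then $p_i(H_i-k)Qu=Qp_i(H_i)u$, which lies in $\cu_{\ge\beta+\alpha_i}u$. Also, polynomials in the $H_j$ preserve each $\cu_{\beta'}$. It follows that $p_i(H_i-k)$ maps $\cu_{\ge\beta}u$ into $\cu_{\ge\beta+\alpha_i}u$ whenever $\beta_i=k$.

Apply this for $k=0,\dots,M-1$ and for each $i\in I$. Then use the factors $H_j$ of $1-\pi_j$, $j\in J$. We find that $\Lambda_{I,J,L}u$ is a combination of terms $Vu$, where $V$ is a monomial that covers $I\cup J$ and whose degree $\beta$ satisfies $\beta_i\ge M$ for all $i\in I$.

Now let $V$ be any monomial of degree $\beta$ that covers $I\cup J$, with $\beta_i>hd$. We claim that $V$ is a combination of products $YV'$, where $Y\in\fn^i$ is a root vector of the basis, $V'$ is a monomial that covers $I\cup J$, and $YV'$ has degree $\beta$. Indeed, $V$ has more than $d$ factors in $\fn^i$, whereas at most $d$ factors are needed to cover $I\cup J$. So there is a spare factor $Y\in\fn^i$, and we move it to the left end. By Remark \ref{rmon}(ii), the commutator terms are handled by induction on the length.

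Each application of the claim lowers every coordinate of the degree by at most $h$. Since $M-h(d-1)>hd$, we can apply it once for each $i\in I$. The extracted factors form an element of $\cd_I^0$, and what remains lies in $\cu\cd_{I\cup J}$ by Remark \ref{rmon}(ii).
\end{proof}

We turn to two estimates on $N$. Let $R_yf(x)=f(xy)$ and $T_\chi=\int_N\chi(y)R_y\,dy$. For an operator $T$, define its dilate $T_t$ by $(T_tf)\circ\dz_t=T(f\circ\dz_t)$. Dilation respects products and preserves the operator norm on $L^2(N)$, which we denote by $\|\cdot\|$. For $D\in\cd_I^0$, the dilate $D_t$ is the action of $D$ at height $t$.

Let $\ck_I$ be the class of operators $T=\sum_DDT_{\chi_D}$, where $D$ runs over the monomials spanning $\cd_I^0$ and the $\chi_D$ are Schwartz functions. By $\|T\|_*$ we denote a Schwartz norm of $(\chi_D)$. Its order may increase finitely many times in the course of a proof.

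Let $G_i=\exp(\fg_{\alpha_i}\oplus\fg_{2\alpha_i})$. Let $P^i$ be the average of $R_y$ over $y\in G_i$ with respect to a symmetric, smooth, compactly supported probability density. It is self-adjoint. Its dilate by $t$ depends only on $\lz=t_i$, and is denoted by $P^i_\lz$. As in (P3), the operator $\sup_\lz|P^i_\lz f|$ is bounded on $L^2(N)$. For a vector $\lz$ of positive numbers, write $\langle\lz\rangle=\prod_i\max(\lz_i,1/\lz_i)$, and set
$$e^i_\lz=\mathbf 1_{\{\lz\le1\}}\,\mathrm{Id}-P_\lz^i\qquad(\lz>0).$$

The passage to convolution powers in the next proof goes back to Christ \cite{Chr} and Ricci--Stein \cite{RS}.

\begin{lem}\label{l3}
Let $T\in\ck_I$, $i\in I$ and $\lz>0$. Then $e_\lz^iT\in\ck_I$,
$$\|e^i_\lz T\|_*\ls\langle\lz\rangle^C\|T\|_*\qquad\text{and}\qquad\|e^i_\lz T\|\ls\langle\lz\rangle^{-\ez}\|T\|_* .$$
\end{lem}

\begin{proof}
The first two assertions follow from $R_yDT_\chi=(\Ad(y)D)R_yT_\chi$ and Remark \ref{rmon}(ii). Let $\eta$ be the Schwartz function with $T=T_\eta$. For $\lz\le1$, the kernel of $(1-P^i_\lz)T$ has $L^1$ norm $\ls\lz\|T\|_*$. It remains to estimate $P_\lz^iT$ for $\lz>1$.

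Let $N^i=\exp\fn^i$, and let $L^i$ be the subgroup corresponding to the roots with $\beta_i=0$, so that $N=L^iN^i$. Since $\cd_I^0\subset\fn^i\cu$, the integral of $\eta$ over each coset of the normal subgroup $N^i$ vanishes. Hence
$$T=\int_{N^i}\Theta_z(R_z-1)\,dz,\qquad\Theta_z=\int_{L^i}\eta(wz)R_w\,dw .$$
Dilate by $1/\lz$ in the $i$-th parameter. This turns $P_\lz^i$ into $P^i$, leaves $\Theta_z$ unchanged, and reduces $\|\log z\|$ by a factor of at least $\lz$. So it is enough to prove that
\begin{equation}\label{smooth}
\|P^i\Theta(R_{\exp Y}-1)\|\ls\|Y\|^\ez\qquad(Y\in\fn)
\end{equation}
for $\Theta=\int_{L^i}\theta(w)R_w\,dw$, where a suitable Schwartz norm of $\theta$ is at most $1$. We may assume $\|Y\|\le1$.

Put $B=R_{\exp Y}-1$ and $U=(P^i\Theta)^*P^i\Theta$. We have $\|P^i\Theta B\|^2\le2\|UB\|$ and $\|U^kB\|^2\le2\|U^{2k}B\|$. Thus \eqref{smooth} follows once $\|U^kB\|\ls\|Y\|^\ez$ for one power $k$ of $2$.

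In exponential coordinates, $U^k=\int R_{\Psi(\omega)}\,\varrho(\omega)\,d\omega$. Here $\varrho$ is a Schwartz function on a Euclidean space, and $\Psi$ is the polynomial map that multiplies $4k$ elements of $L^i$ and $G_i$. These two subgroups generate $N$, so for large $k$ the differential of $\Psi$ is onto at some point. Let $\Delta\not\equiv0$ be a maximal minor of this differential, computed in a left-invariant frame of $N$. By Cramer's rule there is a polynomial vector field $\widetilde Y$, linear in $Y$, such that $\widetilde Y(g\circ\Psi)=\Delta\cdot(Yg)\circ\Psi$ for all smooth $g$.

For $0<\kappa\le1$, split $\varrho=\varrho_0+\varrho_1$ by a smooth cut-off in $\Delta/\kappa$, so that $|\Delta|\le2\kappa$ on the support of $\varrho_0$ and $|\Delta|\ge\kappa$ on that of $\varrho_1$. Since $\Delta$ is a nonzero polynomial, $\|\varrho_0\|_1\ls\kappa^c$ for some $c>0$. Integration by parts gives
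$$\Bigl|\int(Yg)\circ\Psi\ \varrho_1\Bigr|=\Bigl|\int g\circ\Psi\ \operatorname{div}(\varrho_1\widetilde Y/\Delta)\Bigr|\ls\kappa^{-2}\|Y\|\,\|g\|_\infty .$$
Finally, $Bg=\int_0^1YR_{\exp sY}g\,ds$. So $U^kB$ is convolution with a measure of total variation $\ls\kappa^c+\kappa^{-2}\|Y\|$. Take $\kappa=\|Y\|^{1/4}$.
\end{proof}

For a function $\Phi$ on $N\times\rr_+^I$, define the \emph{radial maximal function}
$$\Phi^*(x)=\sup_{t\in\rr_+^I}\Bigl(\int_{[1,2]^I}|\Phi(x,t\sz)|^2\,\frac{d\sz}\sz\Bigr)^{1/2}.$$
The next lemma is a multi-parameter estimate for maximal truncations, in the spirit of Cotlar's inequality. The operators $P^i$ do not commute, so the order of the factors matters in its proof.

\begin{lem}\label{l4}
Let $T\in\ck_I$ and $t'\in\rr_+^{[d]\setminus I}$. Let $F\in L^2(N\times\rr_+^I,dx\,ds/s)$ vanish when $\max_is_i$ is large, and put
$$\Phi(\cdot,t)=\int_{s\ge t}T_{(s,t')}\bigl[F(\cdot,s)\bigr]\,\frac{ds}s,\qquad t\in\rr_+^I .$$
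Then $\|\Phi^*\|_2\ls\|T\|_*\|F\|_2$, uniformly in $t'$.
\end{lem}

\begin{proof}
The case $I=\emptyset$ is trivial. After a dilation, all coordinates of $t'$ equal $1$, and we omit $t'$. By monotone convergence we may assume that $F$ has compact support in $s$. We normalize $\|T\|_*\le1$.

We first show that, for $T',T''\in\ck_I$,
\begin{equation}\label{ao}
\|(T'_s)^*T''_{\tilde s}\|\ls\langle s/\tilde s\rangle^{-\ez}\|T'\|_*\|T''\|_* .
\end{equation}
Choose $i$ for which $|\log(s_i/\tilde s_i)|$ is largest. By taking adjoints we may assume $s_i<\tilde s_i$. With $\nu=(s_i\tilde s_i)^{1/2}$, write
$$(T'_s)^*T''_{\tilde s}=(P^i_\nu T'_s)^*T''_{\tilde s}+(T'_s)^*(1-P_\nu^i)T''_{\tilde s},$$
and apply Lemma \ref{l3} to both terms. This gives \eqref{ao}.

For $J\subset I$ and $\lz\in\rr_+^J$, let $T^{J,\lz}$ be the result of applying the operators $e^j_{\lz_j}$, $j\in J$, to $T$, starting with the smallest $j$. Lemma \ref{l3} gives $\|T^{J,\lz}\|_*\ls\langle\lz\rangle^C$. Since $\|e^j_{\lz_j}\|\le2$, it also gives, for each $j\in J$,
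$$\|T^{J,\lz}\|\ls\langle\lz_j\rangle^{-\ez}\prod_{i\in J,\ i<j}\langle\lz_i\rangle^C .$$
Take a geometric mean of these bounds, with weights that decrease quickly in $j$. We obtain $\|T^{J,\lz}\|\ls\langle\lz\rangle^{-\ez}$. Together with \eqref{ao}, this shows that
$$\|(T^{J,\lz}_s)^*T^{J,\lz}_{\tilde s}\|\ls\min\{\langle\lz\rangle^{-2\ez},\ \langle\lz\rangle^C\langle s/\tilde s\rangle^{-\ez}\}.$$
For fixed $s_J$, Schur's test in the remaining variables therefore yields
\begin{equation}\label{syn}
\Bigl\|\int T_s^{J,\lz}[F(\cdot,s)]\,\frac{ds_{I\setminus J}}{s_{I\setminus J}}\Bigr\|_2^2\ls\langle\lz\rangle^{-\ez}\int\|F(\cdot,s)\|_2^2\,\frac{ds_{I\setminus J}}{s_{I\setminus J}} .
\end{equation}

Now observe that $\mathbf 1_{\{s_i\ge t_i\}}\mathrm{Id}=P^i_{t_i}+(e^i_{t_i/s_i})_s$. Expand the scalar factors $\mathbf 1_{\{s_i\ge t_i\}}$ in increasing order of $i$. Each time, place the new factor to the right of all the operators $P$, and to the left of all the operators $e$, obtained so far. This gives
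$$\Phi(\cdot,t)=\sum_{J\subset I}\Bigl(\prod_{i\in I\setminus J}P^i_{t_i}\Bigr)\Phi_J(\cdot,t_J),\qquad
\Phi_J(\cdot,t_J)=\int_{\rr_+^I}T_s^{J,\,t_J/s_J}[F(\cdot,s)]\,\frac{ds}s .$$
Dominate the operators $P^i_{t_i}$ by their maximal operators, and dominate the integral over a block in $t_J$ by the integral over $\rr_+^J$. Then
$$\|\Phi^*\|_2\ls\sum_{J\subset I}\|\Phi_J\|_{L^2(dx\,dt_J/t_J)} .$$
Substitute $s_J=t_J/\lz$ in $\Phi_J$. Minkowski's inequality in $\lz$ and \eqref{syn} bound each term by $C\|F\|_2\int\langle\lz\rangle^{-\ez/2}\,d\lz/\lz\ls\|F\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If $A(u)$ is finite at $x$, it is finite for some rational $r$ and $\tau$. Left translations by $A$ preserve the problem and allow us to take $\tau=1$. So it suffices to prove convergence almost everywhere on a compact set $E$ on which $A(u)(\cdot;R,1)$ is bounded, for a fixed $R$.

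Choose $r_1<R$, then $r<r_1/2$, and then $r_0<\min(r,1/4)$, so small that
\begin{equation}\label{ap}
B_{r_1}B_{r_1}\subset B_R,\qquad B_rB_r\subset\dz_\sz B_{r_1},\qquad B_{r_0}B_{r_0}\subset\dz_\sz B_r
\end{equation}
for all $\sz\in[e^{-r},e^r]^d$.

{\it Step 1: sampling from $E$.} For $c>0$, let $E'$ be the set of $x\in E$ such that $|E\cap x\dz_tB_{r_1}|\ge c\,t^{2\rho}$ whenever $\max_it_i\le e^{r_1}$. By (P3)(c), these sets exhaust $E$ up to a null set as $c\to0$. Fix $c$, and put
$$\Omega_I=\bigcup_{x\in E'}\Gamma_I(x;r_1).$$
Let $(y,t)\in\Gamma_I(x;r_1)$ with $x\in E'$. By \eqref{ap}, $(y,t)\in\Gamma_I(x';R)$ for every $x'\in E\cap x\dz_tB_{r_1}$. Hence, by Fubini's theorem,
\begin{equation}\label{energy}
c\iint_{\Omega_I}|\nabla_Iu|^2\,dy\,\frac{dt}t\le\int_EA(u)(x';R,1)^2\,dx'<\infty\qquad(I\ne\emptyset).
\end{equation}
The left side is also finite for $I=\emptyset$, because $\Omega_\emptyset$ is relatively compact. Let $F$ be the finite family of functions $F_{I,D'}=\mathbf 1_{\Omega_I}D'u$, where $D'$ runs over the monomials spanning $\cd_I$. Thus $F\in L^2(dy\,dt/t)$.

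{\it Step 2: a local reproducing formula.} Take $\zeta\in C^\infty(\rr_+)$ with $\zeta=1$ on $(0,e^{-r}]$ and $\zeta=0$ on $[e^r,\infty)$, and put $\tilde\zeta(s)=s\zeta'(s)$. For a smooth function $v$ of $t_i$, and for $t_i<e^{-r}$, the fundamental theorem of calculus gives
$$v(t_i)=(1-\pi_i)v(t_i)-\int_{t_i}^\infty\zeta\,H_i\pi_iv\,\frac{ds_i}{s_i}-\int_0^\infty\tilde\zeta\,\pi_iv\,\frac{ds_i}{s_i}.$$
Apply this in every variable. For $\max_it_i<e^{-r}$ we obtain
\begin{equation}\label{rep}
u(y,t)=\sum_{I\sqcup J\sqcup L=[d]}\pm\int\!\!\int_{s_I\ge t_I}\prod_{i\in I}\zeta(s_i)\prod_{l\in L}\tilde\zeta(s_l)\ \Lambda_{I,J,L}u(y,s)\,\frac{ds_I}{s_I}\frac{ds_L}{s_L},
\end{equation}
where $s=(s_I,t_J,s_L)$.

By Lemma \ref{l2}, $\Lambda_{I,J,L}u$ is a sum of terms $DQu$ with $D\in\cd_I^0$ and $Q\in\cu\cd_{I\cup J}$. In each of them replace $u$ by its mean value from (P2), with $m$ supported in $B_r\times(e^{-r},e^r)^d$. Since $\cd_{I\cup J}$ is $\Ad(S)$-invariant, the factor of $Q$ that lies in $\cd_{I\cup J}$ can be moved inside the average, at the cost of smooth coefficients. The remaining factor of $Q$ is moved onto the density by differentiation. Hence $Qu(z)=\sum_{D'}\int_Sm_{D'}(g)\,D'u(zg)\,dg$, with smooth functions $m_{D'}$ supported in the same set as $m$. It follows that
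\begin{equation}\label{lam}
\Lambda_{I,J,L}u(\cdot,s)=\sum_{D'}\int_{[e^{-r},e^r]^d}T_s^{D',\sz}\bigl[D'u(\cdot,s\sz)\bigr]\,\frac{d\sz}\sz .
\end{equation}
Here $D'$ runs over the monomials spanning $\cd_{I\cup J}$. The operators $T^{D',\sz}$ form a bounded family in $\ck_I$, and their kernels are supported in $B_r$.

Insert \eqref{lam} into \eqref{rep} and replace $D'u$ by $F_{I\cup J,D'}$. Denote the resulting function by $\Phi[F](y,t)$, and extend it by zero to $\max_it_i\ge e^{-r}$. This expression is linear in $F$. We claim that
\begin{equation}\label{agree}
u(y,t)=\Phi[F](y,t)\quad\text{if }x\in E',\ (y,t)\in\Gamma(x;r)\text{ and }\max_it_i<e^{-r}.
\end{equation}
Indeed, in \eqref{rep} we have $s\ge t$, $\max_is_i\le e^r$, and $s_l\ge e^{-r}$ for $l\in L$. Also $y\in x\dz_tB_r\subset x\dz_sB_r$. The formula involves $D'u$ only at the points $(y\dz_sy',s\sz)$ with $y'\in B_r$. By \eqref{ap}, these points lie in $\Gamma_{I\cup J}(x;r_1)\subset\Omega_{I\cup J}$. This proves \eqref{agree}.

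{\it Step 3: the radial maximal function.} Let $F$ be any family in $L^2$ that vanishes when $\max_it_i$ is large. Then
\begin{equation}\label{rad}
\|\Phi[F]^*\|_2\ls\|F\|_2 .
\end{equation}
To see this, consider one term $(I,J,L,D')$; in its range of definition it does not depend on $t_L$. The variables $\sz$ and $s_L$ range over compact sets, so we fix them and use Minkowski's inequality. We bound the integral over a block in $t_J$ by the integral over $\rr_+^J$. For each $t_J$ we then apply Lemma \ref{l4} with $t'=(t_J,s_L)$. Integration in $t_J$, and the Cauchy--Schwarz inequality in $s_L$, give \eqref{rad}.

{\it Step 4: convergence in a narrow domain.} Return to the family $F$ of Step 1. For $\kappa>0$ write $F=F^\kappa+F_\kappa$, where $F^\kappa=F\,\mathbf 1_{\{\min_it_i\ge\kappa\}}$. Then $\|F_\kappa\|_2\to0$ as $\kappa\to0$.

When all $t_i$ are small enough, the terms of $\Phi[F^\kappa](y,t)$ with $J\ne\emptyset$ vanish, and the other terms do not depend on $t$. So $\Phi[F^\kappa](y,t)=g_\kappa(y)$ for such $t$. The function $g_\kappa$ is continuous, being an integral over a compact range of scales of smooth averages of $L^2$ functions.

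Let $x\in E'$ and $(y,t)\in\Gamma(x;r_0)$, with $t$ small. Apply (P2) to $u-g_\kappa(x)$ at $(y,t)$, with a density supported in $B_{r_0}\times(e^{-r_0},e^{r_0})^d$. By \eqref{ap}, only points of $\Gamma(x;r)$ are involved, so \eqref{agree} applies to them. Using (P3)(a), we get
$$|u(y,t)-g_\kappa(x)|\ls\cm\bigl(\Phi[F_\kappa]^*\bigr)(x)+o(1)\qquad(\max_it_i\to0),$$
with an implicit constant independent of $\kappa$. Hence the limiting oscillation of $u$ in $\Gamma(x;r_0)$ is at most $C\cm(\Phi[F_\kappa]^*)(x)$, for every $\kappa$. By \eqref{rad}, this bound tends to $0$ in $L^2(N)$. Therefore $u$ has a finite limit $f(x)$ in $\Gamma(x;r_0)$ for almost every $x\in E'$, and so for almost every $x\in E$.

{\it Step 5: all apertures.} By the theorems of Egorov and Lusin, $E$ is exhausted, up to a null set, by compact sets $E''$ on which the convergence in Step 4 is uniform and $f$ is continuous. Let $x$ be a density point of $E''$, let $r'$ be arbitrary, and let $y\in x\dz_tB_{r'}$. The set $y\dz_tB_{r_0}$ occupies a fixed proportion of $x\dz_tB_{r''}$, where $r''$ depends only on $r'$ and $r_0$. So for small $t$ it contains a point $x''\in E''$, and then $(y,t)\in\Gamma(x'';r_0)$. As $\max_it_i\to0$, we have $u(y,t)-f(x'')\to0$ and $x''\to x$. Thus $u(y,t)\to f(x)$, and the proof is complete.
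\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By hypothesis, two simple roots are not orthogonal. Number them $\alpha_1$ and $\alpha_2$; then $\alpha_1+\alpha_2$ is a root. Put
$$b=\dim\fg_{\alpha_1}+2\dim\fg_{2\alpha_1},\qquad\mu=2\rho-b\alpha_1 .$$
Thus $\mu$ is the sum, with multiplicities, of the positive roots that are not multiples of $\alpha_1$. Hence $\mu_j\ge1$ for every $j$, \emph{including $j=1$}.

The reflection $s_1$ in $\alpha_1$ satisfies $s_1\rho=\rho-b\alpha_1$. So $\mu$ is orthogonal to $\alpha_1$, and $\rho-\mu=-s_1\rho\in W\rho$. By (P1), $t^\mu$ is strongly harmonic.

Let $\Theta=\{\alpha_1\}$. The Laplacian of the rank one space $X_\Theta$ is a multiple of $H_1^2-bH_1+\sum_YY^2$, where $Y$ runs over a suitable basis of $\fg_{\alpha_1}\oplus\fg_{2\alpha_1}$ consisting of root vectors. Let $\chi(\exp Y)=e^{\mathrm i\xi(Y)}$ be a character of $N$, where $\xi$ vanishes on all root spaces except $\fg_{\alpha_1}$ and $\sum_Y\xi(Y)^2=1$. Let $\kappa(s)=s^{b/2}K_{b/2}(s)$, where $K_{b/2}$ is the modified Bessel function. Then
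$$(s\partial_s)^2\kappa-b\,s\partial_s\kappa-s^2\kappa=0,$$
so $\chi(x)\kappa(t_1)$ is harmonic on $X_\Theta$. Define
$$w(x,t)=t^\mu\chi(x)\kappa(t_1).$$
On $X_\Theta\times A_\Theta$, the function $w$ is the product of this harmonic function and the character $t^\mu$ of $A_\Theta$. By (P1), each element of $\dd(X)$ acts on $w$ by the same scalar as on $t^\mu$. Hence $w$ is strongly harmonic.

Put $\omega(t)=\prod_{j\ne1}t_j^{\mu_j}$. On functions of the form $\chi(x)\omega(t)\psi(t_1)$, the basis of $\fs$ acts as follows. A vector $Y\in\fg_{\alpha_1}$ multiplies by $\mathrm i\xi(Y)t_1$, and the other root vectors act as $0$. The vector $H_1$ differentiates $\psi$, and $H_j$ multiplies by $\mu_j$ for $j\neq1$. All the functions $(s\partial_s)^k\kappa$ are bounded and decay exponentially. Therefore, for every $D\in\cu$,
\begin{equation}\label{bump}
Dw=\chi(x)\,\omega(t)\,\psi_D(t_1),\qquad|\psi_D(s)|\ls\min(s,1/s).
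\end{equation}
The decay as $s\to0$ is where $\mu_1\ge1$ is used.

Let $\lz_k=2^{k^2}$. Let $w_k$ be $w$ composed with the left translation that multiplies $t_1$ by $\lz_k$ and fixes the other $t_j$. For $0<c_k\le k$, put $u=\sum_{k\ge1}c_kw_k$. By \eqref{bump}, the series converges locally uniformly with all derivatives, so $u$ is strongly harmonic. Moreover, for $s$ in a compact subset of $\rr_+$, and uniformly in $x$,
\begin{equation}\label{peak}
|Du(x,t)|=\omega(t)\bigl(c_k|\psi_D(s)|+O(2^{-k})\bigr)\qquad\text{when }t_1=s/\lz_k .
\end{equation}

Suppose first that $\cf$ contains a pair $(I,D)$ with $1\in I$ and $\psi_D\not\equiv0$. Take $c_k=k^{-1/2}$. Then $|u|\ls\omega(t)$ by \eqref{bump}, so $u$ has admissible limit $0$ everywhere. Choose a compact interval $[s_0,s_1]\subset\rr_+$ on which $\psi_D$ does not vanish. Consider the part of $\Gamma_I(x;r,\tau)$ where $\lz_kt_1\in[s_0,s_1]$ and $|\log(t_j/\tau)|<r$ for $j\ne1$. For large $k$ these parts are disjoint and have the same positive volume. By \eqref{peak}, each contributes at least a constant multiple of $1/k$ to $A_\cf(u)^2$. This gives (a). The pair $I=[d]$, $D=H_1\cdots H_d$ is of this kind, because $\mu_j\ne0$ and $s^{\mu_1}\kappa(s)$ is not constant. This proves (i).

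Suppose now that $\psi_D\equiv0$ for all $(I,D)\in\cf$ with $1\in I$. Take $c_k=k$. The pairs with $1\in I$ contribute nothing to $A_\cf(u)$. If $1\notin I$, then $t_1$ stays in a compact subset of $\rr_+$ on $\Gamma_I$. There $|Du|\ls\omega(t)$, which is square integrable over $\Gamma_I$. So $A_\cf(u)$ is always finite. On the other hand, \eqref{peak} with $D=1$ shows that $u$ is unbounded on every $\Gamma(x;r,\tau)$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Clearly (i) implies (ii). By Theorem \ref{t1}, (iii) implies (i) almost everywhere. To show that (ii) implies (iii) almost everywhere, we may assume that $u$ is real and that $|u|\le1$ on $\Gamma(x;r)$ for all $x$ in a compact set $E$.

Now $N=\prod_iN_i$, and the ideals $\fs^i$ commute with each other. A change of basis affects $A(u)$ only by a bounded factor. So we may assume that the Laplacian of the $i$-th factor is a multiple of $\Delta_i=H_i^2-b_iH_i+\sum_YY^2$, with $Y$ running over the basis of $\fn^i$. We write $\nabla_i$ for the gradient in this factor. We have $\Delta_iu=0$ for each $i$.

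Let $v(x,t)=\int_N\mathbf 1_E(x\dz_ty)P(y)\,dy$ be the Poisson integral of $\mathbf 1_E$, where $P$ is the product of the rank one Poisson kernels. Put $c=1-\int_{B_{r/2}}P<1$. If $v(x,t)>c$, then $x\dz_tB_{r/2}$ meets $E$. By (P2), each derivative $Du$, $D\in\cu$, is therefore bounded on $\{v>c,\ \max_it_i\le1\}$.

For $J\subset[d]$ and $\sz\in(0,1]^d$, let $\nu_{J,\sz}$ be the product of the measures $\mathbf 1_{(\sz_i,1)}\,dt_i/t_i$ for $i\in J$ and of the unit masses at $\sz_j$ for $j\notin J$. Let $I_0,I_1,\dots,I_m$ be disjoint subsets of $[d]$ whose union contains $J$, with $I_1,\dots,I_m$ nonempty. Let $D_k$ be a product of one basis vector from each $\fs^i$, $i\in I_k$. Let $\phi$ be a smooth function supported in $(c,\infty)$. We claim that
\begin{equation}\label{claim}
\sup_\sz\iint|D_0u|^2\,\Xi^2\,dx\,d\nu_{J,\sz}<\infty,\qquad\text{where }\Xi=\phi(v)\prod_{k=1}^mD_kv .
\end{equation}
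We argue by induction on $|I_0\cap J|$.

Suppose that $I_0\cap J=\emptyset$. We discard the bounded factor $D_0u$. If $m=0$, then $J=\emptyset$ and the integral is $\ls\|v(\cdot,\sz)\|_2^2\le|E|$. If $m\ge1$, H\"older's inequality bounds the integral by a multiple of $\prod_k\|g_k\|_{2m}^2$, where, with $J_k=J\cap I_k$,
$$g_k(x)^2=\int\ \sup_{t_j,\ j\notin J_k}|D_kv(x,t)|^2\,\frac{dt_{J_k}}{t_{J_k}} .$$
The function $D_kv$ is obtained from $\mathbf 1_E$ by a tensor product of convolutions. For $j\notin J_k$, the $j$-th convolution is dominated by the Hardy--Littlewood maximal operator on $N_j$. For $i\in J_k$, the $i$-th kernel is a first derivative of the Poisson kernel, so it has mean zero and satisfies the standard size and smoothness estimates. Apply the Fefferman--Stein inequality \cite{FS}, and the Hilbert-valued Littlewood--Paley theorem on homogeneous groups \cite{FoS}, one factor at a time. This gives $\|g_k\|_{2m}\ls\|\mathbf 1_E\|_{2m}$.

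Suppose next that $i\in I_0\cap J$. Write $D_0=YD'$ with $Y\in\fs^i$, and put $U=D'u$. The functions $U$, $v$ and $D_kv$, $k\ge1$, are annihilated by $\Delta_i$. Choose a smooth $\tilde\phi$, supported in $(c,\infty)$ and equal to $1$ on the support of $\phi$ in $[0,1]$. The chain rule and the Cauchy--Schwarz inequality give
$$|\nabla_iU|^2\,\Xi^2\le\Delta_i(U^2\Xi^2)+CU^2\mathcal E,$$
where
$$\mathcal E=\tilde\phi(v)^2\Bigl(|\nabla_iv|^2\prod_k|D_kv|^2+\sum_k|\nabla_iD_kv|^2\prod_{l\ne k}|D_lv|^2\Bigr)$$
and $k,l$ run from $1$ to $m$. The induction hypothesis applies to $U^2\mathcal E$, with $I_0\setminus\{i\}$ in place of $I_0$. Since $\Xi$ has compact support in $x$,
$$\int_N\int_{\sz_i}^1\Delta_i(U^2\Xi^2)\,\frac{dt_i}{t_i}\,dx=\int_N\Bigl[(H_i-b_i)(U^2\Xi^2)\Bigr]_{t_i=\sz_i}^{t_i=1}dx .$$
The bracketed function is $\ls U^2\Xi^2+|H_iU|^2\Xi^2+U^2\mathcal E$. The induction hypothesis applies to these terms with $J\setminus\{i\}$ in place of $J$. This proves \eqref{claim}.

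Finally, take $\phi=1$ near $1$. At each density point $x$ of $E$, the function $v$ has admissible limit $1$. So there is a rational $\tau<1/e$ such that $\phi(v)=1$ on $\Gamma(x;1,\tau)$. Let $E_\tau$ be the set of points $x\in E$ with this property. By Fubini's theorem,
$$\int_{E_\tau}A(u)(x;1,\tau)^2\,dx\ls\sum_{I\ne\emptyset}\ \sup_\sz\iint\phi(v)^2|\nabla_Iu|^2\,dx\,d\nu_{I,\sz}.$$
This is finite by \eqref{claim}, applied with $m=0$ and $I_0=J=I$. Hence $A(u)$ is finite at almost every point of $E$.
\end{proof}

\end{document}
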